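# Closed exact Lagrangians in Weinstein manifolds can be null-homologous

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eliashberg, Ganatra and Lazarev asked whether every closed exact Lagrangian in a Weinstein manifold is regular, and whether its homology class must be non-zero and indivisible. We show that the answer is no in every dimension 2n ≥ 4. Ramanujam's contractible affine surface contains an exact Lagrangian torus, and so does a finite type Stein structure on ℝ²ⁿ for each n ≥ 3. Null-homologous Lagrangian spheres exist in all odd dimensions n ≥ 3. Exact tori with vanishing Maslov class realize every divisibility.

## 1. Introduction

A Lagrangian L in a Weinstein manifold is *regular* if the Weinstein structure can be deformed, keeping L Lagrangian, until the Liouville field is tangent to L. A closed oriented regular Lagrangian has a non-zero, indivisible homology class [EGL, Lemma 2.4].

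**Problem** ([EGL, Problem 2.5], [El, Problem 5.1]). Is every closed exact Lagrangian in a Weinstein manifold regular? Is its class indivisible, or at least non-zero?

### Previous results

There are positive results for particular ambient manifolds.

- ℂⁿ contains no closed exact Lagrangian (Gromov [Gr]).
- In a cotangent bundle, a closed exact Lagrangian projects to the base by a homotopy equivalence (Abouzaid [Ab], Kragh [Kr]). Husin and Kragh [HK] prove a homological version after certain subcritical handle attachments. In particular, the recent counterexample to the nearby Lagrangian conjecture [OA] has indivisible class.
- Lagrangian spheres are homologically essential in Aₘ Milnor fibres (Seidel [Se]) and in many other affine varieties (Li [Li]).

For Lagrangians with boundary, Breen, Roy and Wang [BRW] recently proved that discs in 4-dimensional Weinstein domains are regular up to deformation equivalence.

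The known non-regular Lagrangians all lie in cobordisms with a non-empty negative end. They are due to Eliashberg–Murphy [EM], Murphy [Mu], Lin [Lin] and Dimitroglou Rizell–Golovko [DG1, DG2]. The paper [DG2] lists the closed case as a central open question.

Muller [Ml] found a Lagrangian sphere in an exotic ℝ⁶ that is not convex at infinity. Seidel and Smith [SS] found a non-displaceable Lagrangian torus in Ramanujam's surface. To my knowledge, no closed exact Lagrangian was known in any contractible Stein manifold.

### New results

We give a smooth affine variety M ⊂ ℂᴺ the Stein structure defined by |z|².

**Theorem A.**

1. For coprime p, q ≥ 2, the surface U = ℂ² ∖ {xᵖ = y^q} contains a closed exact Lagrangian torus.
2. So do Ramanujam's surface and the tom Dieck–Petrie surfaces, which are contractible.
3. For every n ≥ 3 there is a smooth affine variety diffeomorphic to ℝ²ⁿ that contains an exact Lagrangian n-torus.

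Part 3 fails for n = 2, since a complete finite type Stein structure on ℝ⁴ is symplectically standard (see [SS, §1]).

**Theorem B.** There is a finite type Weinstein 2n-manifold containing a null-homologous exact Lagrangian sphere Sⁿ if and only if n is odd and n ≥ 3. The manifold can be taken simply connected.

Requiring a grading, or a non-zero class, does not restore indivisibility.

**Theorem C.** For every integer m ≥ 0 there is a 4-dimensional Weinstein domain W with c₁(W) = 0 and an exact Lagrangian torus L ⊂ W such that:

- [L] is m times an indivisible class;
- the Maslov class of L vanishes for a suitable trivialization of (det_ℂ TW)^{⊗2}.

By [EGL, Lemma 2.4], none of these Lagrangians is regular (take m ≠ 1 in Theorem C).

We do not decide whether connected Lagrangian fillings with non-empty boundary are regular. Nor do we decide whether the spheres of Theorem B can occur with c₁ = 0.

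### Method

We start from the idea of Lekili and Maydanskiy [LM]. They divide a ℂ*-fibration by a free cyclic action that rotates both base and fibre. They then study *matching tori*, swept out by fibre circles over a loop in the base. Their base orbifold has one cone point. Their tori are not exact, because the loop encloses positive area.

We use a quotient with two cone points and let the fibre circles be non-round. The two holonomies can then cancel the enclosed area. Theorems B and C use matching cycles built from immersed curves.

Other borrowed ideas are the use of a cusp to study Ramanujam's surface [SS], Lagrangian suspension, and Thurston's construction of symplectic forms on fibrations. We also separate double points by a momentum coordinate, as in [EG]; compare [OA]. The constructions use no holomorphic curves.

## 2. Preliminaries

For a function φ put λ_φ = −dφ∘J. We abbreviate plurisubharmonic to psh. We use three standard facts.

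**(F1) Stability.** Let L be a closed exact Lagrangian for λ. If λ′ is sufficiently C^∞-close to λ near L, then a small isotopy makes L an exact Lagrangian for λ′. This is Moser's argument for the linear path from λ to λ′. In particular, we may always perturb psh functions to be Morse.

**(F2) Independence of the function** [SS, Lemma 7]. Let φ and φ′ be exhausting strictly psh functions on M, with φ′ complete and of finite type. Then there is an embedding i: M → M such that i\*λ_{φ′} − λ_φ is exact.

On a smooth affine variety, |z|² is complete and of finite type: its gradient grows at most linearly, and it has finitely many critical values. So in Theorem A we may use any exhausting strictly psh function.

**(F3) Flux.** Let (Σ, λ) be a Liouville surface with complete cylindrical ends. Every class in H¹(Σ; ℝ) has a representative α that is a constant multiple of the angle form on each end. The vector field X with ι_X dλ = α is complete. Its time-u flow changes ∫_γ λ by u∫_γ α. Hence curves with independent homology classes can be made simultaneously exact by an ambient isotopy.

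**Lemma 1.** Let M be a smooth affine variety and Ω a complex manifold of the same dimension. Let φ be strictly psh on Ω, and let L ⊂ Ω be a closed exact Lagrangian for λ_φ. Suppose there are holomorphic embeddings ι_k: Ω → M and smooth psh functions φ_k ≥ 0 on M such that φ_k∘ι_k → φ in C^∞_loc. Then M contains an exact Lagrangian diffeomorphic to L.

*Proof.* Add ε_k|z|² to φ_k, with ε_k > 0 so small that convergence near L persists. The new functions are exhausting and strictly psh. Apply (F1) for large k, and then (F2). ∎

## 3. Proof of Theorem A

### 3.1 The complement of a cusp

Put f = xᵖ − y^q. Exchanging the variables if necessary, assume q ≥ 3.

**The quotient.** Let Σ = {f = 1}. The group G of pq-th roots of unity acts freely on Σ × ℂ\* by

$$\xi\cdot(x,y,w)=(\xi^{-q}x,\ \xi^{-p}y,\ \xi w).$$

The map (x, y, w) ↦ (w^q x, wᵖ y) identifies the quotient with U.

Write w = e^{ρ+iθ}. The function |x|² + |y|² + ρ²/2 is G-invariant, exhausting and strictly psh, so it descends to U. Its Liouville form is λ = λ_Σ + ρ dθ.

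The function xᵖ identifies O = Σ/G with ℂ. There are two cone points: 0, of order p, and 1, of order q. Over O ∖ {0, 1}, the projection U → O is a flat bundle with fibre T\*S¹. Its holonomies around 0 and 1 are rotations of orders exactly p and q. In flat trivializations λ = λ_O + ρ dθ, where λ_O is induced by λ_Σ.

**The loop in the base.** Fix a rectangle R = {|s| ≤ ℓ, |r| ≤ ℓ} in O ∖ {0, 1} with dλ_O = dr∧ds. Choose it to meet the segment [0, 1] exactly in {r = 0}, with s increasing towards 1. Fix a flat trivialization over R.

For every sufficiently small a > 0 there is a thin disc neighbourhood Δ of [0, 1], of area a, with

$$\Delta\cap R=\{|r|\le\eta\},\qquad 0<\eta<\ell/2.$$

Stokes' theorem on Σ gives ∫_{∂Δ} λ_O = a.

The oriented boundary ∂Δ consists of four arcs, in this order:

1. the upper side r = η, traversed with s increasing;
2. an arc c₁ around 1;
3. the lower side r = −η;
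4. an arc c₀ around 0.

Parallel transport along c₀, from its upper end to its lower end, carries a function u(θ) to u(θ + α). Along c₁ it carries v(θ) to v(θ + β). The angles α and β have orders p and q in ℝ/2πℤ.

**The fibre circles.** None of e^{iα}, e^{iβ}, e^{2iβ} equals 1. So we may define

$$u=\operatorname{Re}\frac{e^{i\theta}}{1-e^{i\alpha}},\qquad 
v=\operatorname{Re}\left(\frac{e^{i\theta}}{1-e^{i\beta}}+\frac18\,\frac{e^{2i\theta}}{1-e^{2i\beta}}\right).$$

These satisfy

$$u(\theta)-u(\theta+\alpha)=\cos\theta,\qquad v(\theta)-v(\theta+\beta)=\cos\theta+\tfrac18\cos2\theta .$$

Let τ: [−ℓ, ℓ] → [0, 1] be smooth, equal to 0 near −ℓ and to 1 near ℓ. Put

$$g=\cos\theta+\tfrac18\tau(s)(\cos 2\theta-1),\qquad F_+=(1-\tau)u+\tau v,\qquad F_-=F_+-g.$$

These functions do not depend on a. They satisfy

$$(F_+,F_-)=\begin{cases}\big(u(\theta),\ u(\theta+\alpha)\big)&\text{near } s=-\ell,\\[2pt] \big(v(\theta),\ v(\theta+\beta)+\tfrac18\big)&\text{near } s=\ell.\end{cases}\tag{1}$$

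**The torus.** Set δ = 8a, with a so small that δ|∂_sF_±| < ℓ/2. Over R define two cylinders

$$L_\pm=\{\,r=\pm\eta+\delta\,\partial_sF_\pm,\quad \rho=\delta\,\partial_\theta F_\pm\,\}.$$

They are the graphs of d(±ηs + δF_±), so they are Lagrangian.

Over c₀ take the parallel transports of the circle ρ = δu′(θ), starting from the upper end. Over c₁ do the same with ρ = δv′(θ). By (1), these four Lagrangian cylinders fit together smoothly into a torus L.

**L is embedded.** Only L₊ and L₋ could meet. At a common point we would have

$$\partial_\theta g=0\qquad\text{and}\qquad 2\eta+\delta\,\partial_s g=0.$$

Now ∂_θg = −sin θ (1 + ½τ cos θ), which vanishes only for θ ∈ {0, π}. At those angles ∂_sg = ⅛τ′(cos 2θ − 1) = 0. Since η > 0, there is no common point.

**L is exact.** The integral of λ over a fibre circle is δ∫du = 0.

A second generator of H₁(L) is the following loop. It runs in L₊ from (s, θ) = (−ℓ, 0) to (ℓ, 0), and then horizontally over c₁. It continues in L₋ from (ℓ, −β) to (−ℓ, −α), and closes up horizontally over c₀.

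On R the form λ_O − r ds is exact. On L_± we have r ds + ρ dθ = ±η ds + δ dF_±. By (1), the integral of λ over the loop is therefore

$$\int_{\partial\Delta}\lambda_O+\delta\big(v(0)-u(0)\big)+\delta\big(u(0)-v(0)-\tfrac18\big)=a-\frac{\delta}{8}=0.$$

With (F2), this proves part 1. The torus is null-homologous, because U is homotopy equivalent to a torus knot complement and so H₂(U) = 0. ∎

### 3.2 Contractible surfaces

**Lemma 2.** Let M be a smooth affine surface and B ⊂ ℂ² a ball around 0. Let ι: B ∖ {f = 0} → M be a holomorphic embedding. Suppose M has regular functions Φ₁, Φ₂, Φ₃ with

$$\Phi_1\circ\iota=e_1x,\qquad \Phi_2\circ\iota=e_2y,\qquad \Phi_3\circ\iota=e_3/f,$$

where the e_i are holomorphic on B and e_i(0) ≠ 0. Then M contains an exact Lagrangian torus.

*Proof.* Rescale so that e_i(0) = 1. The map (x, y, 1/f) is a closed embedding of U in ℂ³. By part 1 and (F2), U contains a torus L that is exact for φ = |x|² + |y|² + |f|⁻².

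Let Ω ⊂ U be a relatively compact neighbourhood of L. For small ε > 0 put

$$\iota_\varepsilon(x,y)=\iota(\varepsilon^qx,\varepsilon^py),\qquad 
\varphi_\varepsilon=\varepsilon^{-2q}|\Phi_1|^2+\varepsilon^{-2p}|\Phi_2|^2+\varepsilon^{2pq}|\Phi_3|^2 .$$

Since f(ε^q x, εᵖ y) = ε^{pq} f(x, y), we have φ_ε∘ι_ε → φ on Ω as ε → 0. Apply Lemma 1. ∎

**The tom Dieck–Petrie surfaces.** For coprime p, q ≥ 2 these are

$$\Big\{(a,b,c)\in\mathbb C^3:\ \frac{(ac+1)^p-(bc+1)^q}{c}=1\Big\}.$$

They are smooth and contractible [tDP]. Lemma 2 applies with

$$\iota(x,y)=\Big(\frac{x-1}{f},\frac{y-1}{f},f\Big),\qquad \Phi_1=ac+1,\quad \Phi_2=bc+1,\quad \Phi_3=a .$$

**Ramanujam's surface.** Take the cuspidal cubic {X³ = Y²Z} in ℙ². Take a smooth conic {Q = 0} meeting it at two smooth non-inflectional points, with multiplicities 5 and 1. Blow up the transverse intersection point P, and remove the proper transforms of both curves. The result M is a smooth contractible affine surface [Ra].

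Let Λ be a linear form that vanishes at P but not at the cusp [0:0:1]. Put

$$\Phi_1=\frac{X\Lambda}{Q},\qquad \Phi_2=\frac{Y\Lambda}{Q},\qquad \Phi_3=\frac{Z^2\Lambda}{X^3-Y^2Z}.$$

Each denominator vanishes to order one at P, and each numerator vanishes at P. So there is no pole along the exceptional curve, and the Φ_i are regular on M. Both Q and Λ are non-zero at the cusp. Hence Lemma 2 applies in the chart Z = 1, with (p, q) = (3, 2). This proves part 2. ∎

### 3.3 Higher dimensions

Let V ⊂ ℂᴺ be a smooth contractible affine variety containing a closed exact Lagrangian L. We construct such a variety of one higher dimension containing L × S¹.

Choose m ∈ V with |m| > max_L |z|. The linear function h(z) = ⟨z, m⟩/|m|² has h(m) = 1, and |h| < 1 on a neighbourhood Ω of L.

Let I be the ideal of m, and put

$$V^+=\operatorname{Spec}\ \mathcal O(V)[\,w,\ w^{-1}I\,].$$

This is the deformation of V to the normal cone of m, a special case of a Kaliman modification (see [Za]). It is smooth and affine. The set {w ≠ 0} is V × ℂ\*, and the divisor {w = 0} is the vector space T_mV.

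**V⁺ is contractible.** The curve {m} × ℂ\* extends to a line that meets {w = 0} transversally. The group π₁(V × ℂ\*) = ℤ surjects onto π₁(V⁺), and this line kills its generator. So V⁺ is simply connected.

By the Thom isomorphism, H_\*(V⁺, V × ℂ\*) is ℤ in degree 2 and zero otherwise. A disc in the same line generates it, so it maps isomorphically onto H₁(V × ℂ\*). Hence V⁺ is acyclic, and therefore contractible.

**V⁺ contains L × S¹.** The functions (1 − hᵏ)/w are regular on V⁺. On Ω × ℂ\*, as k → ∞,

$$|z|^2+|w|^2+\big|(1-h^k)/w\big|^2\ \longrightarrow\ |z|^2+|w|^2+|w|^{-2}.$$

For the limit function, L × {|w| = 1} is an exact Lagrangian. Lemma 1 applies.

Start from part 2 and iterate. A smooth contractible affine variety of dimension n ≥ 3 is diffeomorphic to ℝ²ⁿ (Dimca–Ramanujam; see [Za] and [SS, §1]). This proves part 3. ∎

## 4. Proof of Theorem B

An even-dimensional Lagrangian sphere has self-intersection ±2. An embedded null-homologous circle in an exact surface bounds positive area, so it is not exact. This proves "only if".

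We build S³ as the join of two null-homologous immersed circles, and remove all double points using a momentum coordinate.

### 4.1 Suspensions

Let Γ: Q × N → (F, λ) be a smooth family of exact Lagrangian immersions of a closed connected manifold N, parametrized by a manifold Q. Let h_q be the primitive of Γ_q\*λ that vanishes at a base point of N.

The form P = dh − Γ\*λ vanishes on TN, so it defines a map P: Q × N → T\*Q. The *suspension*

$$(P,\Gamma):Q\times N\to T^*Q\times F$$

is a Lagrangian immersion, since it pulls λ_can + λ back to dh.

At a double point Γ_q(θ) = Γ_q(θ′), define the *gap* to be P(q, θ′) − P(q, θ) ∈ T_q\*Q. The suspension is injective exactly when all gaps are non-zero.

For N = S¹, the identity dP = −Γ\*ω gives, for V ∈ T_qQ,

$$\operatorname{gap}(V)=\int_\theta^{\theta'}\omega(\partial_V\Gamma,\partial_\theta\Gamma)\,d\theta.\tag{2}$$

### 4.2 A family of immersed circles

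Let (Σ, λ, φ_Σ) be a complete finite type Weinstein once-punctured torus. Let e₀, e₁ be embedded circles that meet transversally once.

For j = 0, 1, choose disjoint small Darboux rectangles R_j with coordinates (x, y). We require that R_j misses e_j and meets e_{1−j} in {y = 0}.

Let S be a thin neighbourhood of e₀ ∪ e₁, of small area a, with S ∩ R_j = {|y| ≤ η}. Its boundary is a single circle, which represents the commutator of e₀ and e₁.

Fix a bump function b(x) ≥ 0 of integral 1. For t ∈ [0, 1] put t₀ = 1 − t and t₁ = t. Define γ_t from ∂S by replacing the side y = η in each R_j by

$$y=\eta-t_j\,a\,b(x).$$

For small a this stays inside R_j. Each γ_t is a null-homologous immersed circle. It is exact, because its period is a − t₀a − t₁a = 0.

Every double point of γ_t lies in some R_j with t_j > 0. We say it has *type j*. The arc joining its two preimages closes up to a loop of class ±[e_j].

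Choose compactly supported closed forms α₀, α₁ dual to the basis e₀, e₁. Let ψ_j^u be their flows, as in (F3). Let Z_σ denote the Liouville flow for time log σ. For (σ, t, v₀, v₁) ∈ ℝ₊ × [0, 1] × ℝ², put

$$\Gamma=Z_\sigma\circ\psi_0^{\,v_0/\sigma}\circ\psi_1^{\,v_1/\sigma}\circ\gamma_t .$$

All these curves are exact, since γ_t is exact and null-homologous.

**Lemma 3.** There is a constant C such that, at every double point of type j, the gap equals

$$\pm\,(dv_j+\sigma c\,dt+c'\,d\sigma)\qquad\text{with } |c|,|c'|\le C .$$

*Proof.* Use the coordinates σ, t and u_k = v_k/σ. Orient the arc between the two preimages so that its loop has class [e_j]. Integrating over this arc, put

$$c=\int\omega(\partial_t\gamma_t,\partial_\theta\gamma_t)\,d\theta,\qquad c'=\int\gamma_t^*\lambda .$$

Both are uniformly bounded. By (2), the gap takes the following values.

- On ∂/∂u_k it is σ∫_{e_j} α_k, which is σ if k = j and 0 otherwise.
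- On ∂/∂t it is σc.
- On ∂/∂σ it is σ⁻¹ times the λ-period of the loop in Γ, that is, u_j + c′.

Finally, σ du_j + u_j dσ = dv_j. ∎

Multiplying (σ, v₀, v₁) by a constant δ replaces Γ by Z_δ∘Γ and P by δP.

### 4.3 The neck

Fix smooth functions t, χ: ℝ → [0, 1] with the following values:

- t(s) = 0 for s ≤ −½, and t(s) = 1 for s ≥ ½;
- χ(s) = 1 for s ≤ −1, and χ(s) = 0 for s ≥ −½.

Given A, B ≥ 1 and δ ∈ (0, 1], put σ = χs² + (1 − χ)δ. Choose smooth functions v₀(s), v₁(s) such that:

- v₀ = As²/2 for s ≤ −1; |v₀′ + A| ≤ 1 on [−1, ½]; and v₀ = 0 for s ≥ 2;
- v₁ = 0 for s ≤ −1; v₁′ = B on [−½, 1]; 0 < v₁′ ≤ B on [1, 2]; and v₁ = δs for s ≥ 2.

This defines a family of curves parametrized by s. Double points of type 0 occur only for s < ½, and those of type 1 only for s > −½.

By Lemma 3 there is a constant E ≥ 1, independent of A, B and δ, such that the absolute value of every gap is as follows.

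| range of s | absolute value of the gap |
|---|---|
| s ≤ −1 | at least A − E |
| −1 ≤ s ≤ 1 | within E of A or of B |
| s ≥ 1 | in (0, B] |

Fix K > 2E + 2C. Let Γ⁻_s be this family with (A, B) = (4K, K). Let Γ⁺_s be the family with (A, B) = (3K, 2K), evaluated at −s.

The table shows that every gap is non-zero. It also shows that, at each s, a gap of Γ⁻ and a gap of Γ⁺ have different absolute values.

Write T\*ℝ = ℝ² with coordinates (s, r). The suspension of Γ⁻_s × Γ⁺_s is

$$(s,\theta_1,\theta_2)\mapsto\big(s,\ P^-(s,\theta_1)+P^+(s,\theta_2),\ \Gamma^-_s(\theta_1),\ \Gamma^+_s(\theta_2)\big)\in\mathbb R^2\times\Sigma\times\Sigma.\tag{3}$$

Each of its gaps is a gap of one factor, or a sum of one gap from each factor. None is zero. So (3) is a Lagrangian embedding for every δ.

### 4.4 The ambient manifold

Give ℝ² × Σ the Weinstein structure with form ½(r ds − s dr) + λ and function s² + r² + φ_Σ.

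For s ≤ −1 we have Γ⁻_s = Z_{s²}∘γ_\*, where the curve γ_\* does not depend on δ. Let h_\* be its primitive. The suspension of Z_{s²}∘γ_\* over s < 0 is

$$\mathcal C^-=\{(s,\ 2s\,h_*(\theta),\ Z_{s^2}\gamma_*(\theta))\}.$$

It is embedded, because its gaps are ±s(4K + 2c′) ≠ 0. It is invariant under the Liouville flow. Hence it meets a large level set in a Legendrian knot contained in {s < −4}.

Attach a Weinstein 2-handle to the sublevel set along this knot, and complete [CE]. Call the result Y⁻.

This changes the manifold and its form only along the forward flow of a small neighbourhood of the knot. The same can be arranged for the Lyapunov function, by patching with a cut-off that is constant along trajectories. Thus the region {s > −4} is unchanged. We count the new part as lying in {s < −4}.

The core of the handle, extended along 𝒞⁻ up to s = −2, is an embedded Lagrangian disc D⁻ ⊂ Y⁻. We call its part −3 ≤ s ≤ −2 the *collar*.

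Construct D⁺ ⊂ Y⁺ from Γ⁺ in the same way, with the handle in {s > 4}. None of these objects depends on δ. Now put

$$X=\big(Y^-_{s<4}\times\Sigma\big)\ \cup\ \big(\Sigma\times Y^+_{s>-4}\big),$$

glued along the common part {|s| < 4} of ℝ² × Σ × Σ. Here Y⁻ contains the first copy of Σ, and Y⁺ contains the second.

The product Liouville forms and Lyapunov functions agree on the overlap. Both halves {s ≤ 0} and {s ≥ 0} are invariant under the flow. So X is a complete finite type Weinstein 6-manifold.

### 4.5 The caps

**A neighbourhood of D⁻.** There is a Weinstein neighbourhood map ν, from a neighbourhood of the zero section of T\*D⁻ to Y⁻, such that on the collar

$$\nu(q,\ \kappa\,ds)=q+\kappa\,\partial_r\quad\text{for small }\kappa.\tag{4}$$

To see this, foliate a neighbourhood of the collar by products of a segment in the r-direction with a short arc in Σ transverse to Γ⁻_s. These leaves are Lagrangian and transverse to D⁻. By [We] they can be identified symplectically with cotangent fibres.

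The function s is constant on the leaves. Its Hamiltonian flow is therefore translation by multiples of ds in T\*D⁻, and translation in r in Y⁻. This gives (4). The relative neighbourhood theorem extends ν over the rest of D⁻.

**A family of curves over D⁻.** Identify D⁻ with a round disc so that s is radial on the collar. Choose concentric discs D₁ ⊂ int D₂ disjoint from the collar. Choose functions t, u₀, u₁ on D⁻ as follows.

- t takes values in [0, 1], with t = 0 on D₁ and t = 1 outside D₂.
- u₁ equals −s on the collar, and |du₁| > C|dt| outside D₁. A radial function that is steep on D₂ ∖ D₁, with its only critical point at the centre, will do.
- u₀ vanishes on the collar, and |du₀| > C|dt| on D₂. A large linear function, cut off outside D₂, will do.

By Lemma 3, the family with parameters (1, t, u₀, u₁) has non-zero gaps. Hence so does the family with parameters (δ, t, δu₀, δu₁), and its momenta are O(δ).

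For small δ, the map ν × id carries the suspension of this last family to an embedded Lagrangian D² × S¹ in Y⁻_{s≤−2} × Σ. On the collar its parameters are (δ, 1, 0, −δs), which are those of Γ⁺_s. By (4), it coincides there with (3).

Construct a cap S¹ × D² over D⁺ in the same way. Choose δ small enough for both caps. The two caps and the part |s| ≤ 2 of (3) form an embedded Lagrangian

$$L=(D^2\times S^1)\cup([-2,2]\times S^1\times S^1)\cup(S^1\times D^2)\cong S^3 .$$

It is exact because it is simply connected.

### 4.6 The homology class

The hypersurface X₀ = {s = 0} is homotopy equivalent to Σ × Σ, so H₃(X₀) = 0. Therefore the map

$$H_3(X)\to H_3(X,X_0)=H_3(X_{s\le0},X_0)\oplus H_3(X_{s\ge0},X_0)$$

is injective.

The left half of L is a map of pairs

$$(D^2,\partial D^2)\times S^1\to (Y^-_{s\le0},Y^-_{s=0})\times\Sigma.$$

Scale to zero the momentum contributed by the second factor. Then contract the family of curves in the second factor to γ₀, within its contractible parameter space. This is a homotopy of maps of pairs, and it ends at a product map.

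The class of the left half is thus a cross product with [γ₀] = 0. The same holds for the right half. Hence [L] = 0.

### 4.7 From n to n + 2

Let T ⊂ F be a null-homologous Lagrangian Sⁿ in a complete finite type Weinstein manifold, with n ≥ 3. Repeat §§4.3–4.6 with the first copy of Σ replaced by F, and with Γ⁻_s = Z_{σ(s)}(T). Only the following points change.

- Γ⁻ has no double points. So (3) is embedded because the gaps of Γ⁺ are non-zero.
- The handle of Y⁻ has index n + 1, and D⁻ is an (n+1)-disc. The functions t, u₀, u₁ are chosen on it as before.
- In the proof of (4), replace the transverse arcs by the cotangent fibres of a Weinstein neighbourhood of Γ⁻_s.
- Over D⁺, use the constant family Z_δ(T).

The result is a Lagrangian (Dⁿ⁺¹ × S¹) ∪ (Sⁿ × D²) = Sⁿ⁺². We have H_{n+2}(F × Σ) = 0, and the classes of the two halves are cross products with [γ₀] = 0 and [T] = 0. So this sphere is null-homologous.

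Finally, in dimension at least 6 we can kill π₁(X) by attaching subcritical Weinstein 2-handles. This does not affect L. ∎

## 5. Proof of Theorem C

**The fibre.** Let F be a flat torus with three punctures, framed by a constant vector field. Let A₁, A₂, A₃ be parallel straight circles, with one puncture in each complementary annulus. Let A₀ be a straight circle meeting each of them once. These four circles form a basis of H₁(F). Orient them so that

$$A_1\cdot A_0=A_2\cdot A_0=1,\qquad A_3\cdot A_0=-1 .$$

Let τ_i be the Dehn twist about A_i, acting on homology by x ↦ x + (A_i·x)A_i. The embedded curve

$$B=\tau_0^{1-m}\tau_1\tau_2\tau_3^{-1}(A_0)$$

has class A₁ + A₂ + A₃ + mA₀.

For i = 1, 2, 3, the map τ_iτ₀ takes A_i to ±A₀, and (τ_iτ₀)³ reverses A₀. So there is a product y_i of these twists and their inverses that takes A_i to B, up to oriented isotopy. Each y_i preserves the framing up to homotopy, because straight circles have winding number zero.

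**The base.** Let S be the oriented surface obtained from the annulus S¹ × [0, 5] by attaching three bands. The i-th band runs from (θ_i, 0) to (θ_i, 5), where the θ_i are distinct.

Put K_j = S¹ × {j}. Let d_i be the arc that runs from (θ_i, i) down to (θ_i, 0), along the i-th band, and down from (θ_i, 5) to (θ_i, 4).

Let γ be the oriented band sum of K₁, K₂, K₃ and −K₄ along d₁, d₂, d₃. It is a single immersed circle, of class 2[S¹]. Its only double points occur where the two strands along d_i cross K_j, for j < i.

**The smooth torus.** Let π: 𝓔 → S be the F-bundle that is trivial over the annulus and glued by y_i across the i-th band. Over γ, take the following family of fibre circles:

- A_i over K_i, for i = 1, 2, 3;
- B over K₄;
- along both strands of d_i, the curve A_i before the band and B after it, joined by an isotopy over the band.

At each double point of γ the two fibre circles are A_i and A_j with i ≠ j, which are disjoint. So the family sweeps out an embedded torus L.

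The circles over the three strips of the band sum give a homology

$$[L]=\sum_{i=1}^3[S^1\times A_i]-[S^1\times B]=-m\,[S^1\times A_0].\tag{5}$$

The class [S¹ × A₀] is indivisible. Indeed, it meets once the product of a proper arc across the annulus with a proper arc in F that crosses A₀ once.

**The Weinstein structure.** We use the Thurston-type construction of almost Stein structures, as in [LVW].

Complete S and F with cylindrical ends. Give them Stein functions φ_S, φ_F ≥ 0 that are exponential on the ends. By (F3), we may assume that γ is exact in S, and that B and the disjoint curves A₁, A₂, A₃ are exact in F.

Choose complex structures on the fibres of 𝓔, and a fibrewise strictly subharmonic function h ≥ 0. We require both to agree with those of F over the annulus and outside a fibrewise compact set. Such functions exist locally on S and form a convex set, so a partition of unity gives h.

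Extend the fibre complex structures to an almost complex structure J on 𝓔. Choose J to make π holomorphic and to be a product outside a fibrewise compact set. Put

$$f_K=h+K\,\varphi_S\circ\pi,\qquad \lambda_K=-df_K\circ J=\lambda_0+K\pi^*\lambda_S .$$

Apply (F3) fibrewise over the bands, so that every fibre circle of L becomes exact. Then λ₀|_L = dg + k dt, where t is the parameter of γ and g, k are smooth functions on L.

Since L is embedded and γ is immersed, there is a compactly supported section β of π\*T\*S with β|_L = −k dt. Because γ is exact, λ_K + β restricts to an exact form on L for every K.

Choose c so that the compact surface S and π(supp β) lie in {φ_S < c}, and work over {φ_S ≤ 2c}. For large K, the form d(λ_K + sβ) tames J for all s ∈ [0, 1]. This follows by compactness from four facts:

- dλ₀ tames J on the fibres;
- dβ vanishes on the fibres;
- π\*dλ_S(v, Jv) > 0 for non-vertical v;
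- everything is a product outside a fibrewise compact set.

Let W be a regular sublevel set of f_K at a level close to 3Kc/2. It is compact and lies over {φ_S < 2c}. For large K, its interior contains L, supp β and a chain realizing (5).

The Liouville field Z of λ_K satisfies df_K(Z) = dλ_K(Z, JZ). So (W, λ_K, f_K) is a Weinstein domain, up to a small Morse perturbation that is harmless by (F1).

Moser's argument for λ_K + sβ has compact support in the interior of W. It isotopes L to an exact Lagrangian for λ_K. The class [S¹ × A₀] is indivisible in H₂(W), since its image in H₂(𝓔) is. So (5) gives the claim about [L].

**The Maslov class.** The maps y_i preserve the framing of F up to homotopy. Hence it extends to a trivialization of the vertical tangent bundle. Together with a framing of S, this trivializes TW as a complex bundle, so c₁(W) = 0.

The Maslov class of L vanishes on the fibre circle A₁, which has winding number zero. On a loop covering γ once, it takes an even value 2μ, because L is orientable.

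Choose x ∈ H¹(S; ℤ) with x([S¹]) = 1, so that x([γ]) = 2. Change the trivialization of (det_ℂ TW)^{⊗2} by the class ±μ·π\*x. This does not affect the fibre circle, and for the right sign it cancels 2μ. The Maslov class now vanishes. ∎
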